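\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\q}{\mathfrak q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\TopO}{\mathrm{Top/O}}
\newcommand{\TopPL}{\mathrm{Top/PL}}
\newcommand{\GO}{\mathrm{G/O}}
\newcommand{\GPL}{\mathrm{G/PL}}
\newcommand{\GTop}{\mathrm{G/Top}}
\newcommand{\BSO}{\mathrm{BSO}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
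\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Exotic smooth structures that survive in all finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed smooth manifolds which are homeomorphic to irreducible locally symmetric spaces of noncompact type, and none of whose finite covers admits a Riemannian metric of nonpositive curvature. The finite covers of a single locally symmetric space carry infinitely many such smoothings, no two of which have diffeomorphic finite covers. This holds, for instance, for every closed manifold modelled on the symmetric space of $\SO(2m,3)$, $m\ge2$. The smoothings come from cohomology classes of odd degree. We detect them using flat tori whose homology classes, by the congruence subgroup property, lift to every finite cover.
\end{abstract}

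\maketitle

\section{Introduction}

This note shows that a closed locally symmetric space can carry exotic smooth structures which no finite cover removes. Call two closed smooth manifolds \emph{commensurable} if they have diffeomorphic finite covers. Throughout the paper,
\[
r \text{ is an odd positive integer and } r+3 \text{ is not a power of } 2,
\]
so $r=3,7,9,11,15,\dots$. Let $M$ be a closed manifold modelled on the symmetric space of $\SO(n,r)$ with $n>r$, or of $\SU(n,r)$ with $n\ge r$. Suppose that its fundamental group comes from a quadratic or hermitian form as in Section~\ref{TORI}; for $\SO(n,r)$ with $n$ even this is automatic. We prove that \emph{the smoothings of the finite covers of $M$ represent infinitely many commensurability classes} (Theorem~\ref{Main}). Only the class of $M$ contains a manifold of nonpositive curvature. The smallest examples have dimension $12$. For $r=3$ the examples remain pairwise incommensurable as PL manifolds.

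Eberlein asked whether nonpositive curvature is inherited by every closed smooth manifold in the same homotopy type. Okun \cite{Ok} found counterexamples in higher rank, and Aravinda and Farrell \cite{AF1} found others in rank one. Okun's manifolds are connected sums of a locally symmetric space with an exotic sphere. For the rank one symmetric spaces, see \cite{FJ1,FJ3,AF2} and, most recently, \cite{BB}. A connected sum with a sphere $\Sigma$ becomes standard in any cover whose degree is a multiple of the order of $\Sigma$. Likewise, every smoothing of a torus, or of a real hyperbolic manifold defined by a quadratic form, becomes standard in a finite cover if the dimension is at least $5$ (Remark~\ref{Good}). It is therefore natural to ask whether smooth rigidity, and with it a positive answer to Eberlein's question, can be recovered by passing to finite covers. Our theorem shows that neither can. We know of no earlier smoothing of a closed locally symmetric space of dimension at least $5$ that stays exotic in all finite covers. In dimension $4$, the preprint \cite{Cond} derives such examples conditionally from recently proposed exotic $4$-spheres. Those are exotic already in the universal cover, which cannot happen in higher dimensions.

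Section~\ref{HOM} is purely topological. It produces smoothings from cohomology classes of degree $r$, and shows that such a smoothing can become standard in a cover only if the class becomes divisible there by a certain prime. In Section~\ref{TORI} we find a homology class of infinite order which lifts to all finite covers, and so bounds this divisibility. In Section~\ref{APP} we let the commensurator act on the smoothings and count its orbits.

Several ingredients are adapted from earlier work. The intersection argument in Lemma~\ref{Orth} is of the kind introduced by Millson and Raghunathan \cite{MR} and applied to flats in \cite{AN,Ts}. Lemma~\ref{Unit} is a case of the restriction principle for holomorphic forms studied in \cite{CV}. Deligne \cite{De} and Hill \cite{Hi} used the congruence subgroup property, in a different way, to obtain classes of degree $2$ that survive in all finite covers. The passage from diffeomorphism to concordance follows \cite{FJ1,Ok}.

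\section{\label{HOM}Homology classes and smooth structures}

For a finite complex $Y$ put $\cS(Y)=[Y,\TopO]$. The space $\TopO$ is an infinite loop space with finite homotopy groups, so $\cS(Y)$ is a finite abelian group. If $M$ is a closed smooth manifold of dimension at least $5$, then $\cS(M)$ is the set of concordance classes of smoothings of $M$. The given smoothing corresponds to $0$, and lifting a smoothing to a cover corresponds to pulling back. The same holds for PL structures and $\TopPL$ \cite[Essay IV]{KS}.

Write $\Sigma Y$ for the reduced suspension of $Y$ with a disjoint base point added, and identify $H^{r+1}(\Sigma Y)$ with $H^r(Y)$. The fibration $\TopO\to\GO\to\GTop$ gives a natural exact sequence of abelian groups
\begin{equation}\label{seq}
[\Sigma Y,\GO]\xrightarrow{\ j\ }[\Sigma Y,\GTop]\xrightarrow{\ \delta\ }\cS(Y).
\end{equation}
Localizing the spaces at a prime $p$ preserves exactness and replaces $\cS(Y)$ by its $p$-primary subgroup. We need the following facts from surgery theory.

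\begin{Theorem}\label{Surgery}\leavevmode
\begin{enumerate}
\item[(a)] For $i>0$, the group $\pi_i(\GTop)$ is $\Z,0,\Z/2,0$ when $i\equiv0,1,2,3\pmod4$. Localized at $2$, the space $\GTop$ is a product of Eilenberg--MacLane spaces. Localized at an odd prime, it is homotopy equivalent to $\BSO$.
\item[(b)] Let $t\ge2$. The group $\pi_{4t}(\GO)$ has rank one. Its image in $\pi_{4t}(\GTop)$ has finite index divisible by $2^{2t-1}-1$. Its image in $\pi_{4t}(\BSO)$ has finite index, divisible by an odd prime $p$ only if $p-1$ divides $2t$.
\item[(c)] If $r=3$ or $r\equiv1\pmod4$, there is a class $\kappa\in H^{r+1}(\GTop;\Z/2)$ which is nonzero on $\pi_{r+1}(\GTop)$ and pulls back to zero on $\GO$. For $r=3$ it already pulls back to zero on $\GPL$.
\end{enumerate}
\end{Theorem}

Part (a) is due to Sullivan and Kirby--Siebenmann; see \cite[Chapter 4]{MM}. The two indices in (b) are the orders of $bP_{4t}$ and of the image of $J$ \cite{KM,Ad}. For $r=3$, the class in (c) is the Kirby--Siebenmann class $\GTop\to B(\TopPL)=K(\Z/2,4)$, which is onto on $\pi_4$ because $\pi_3(\GPL)=0$. For $r\equiv1\pmod 4$ it is the Kervaire class of Brumfiel, Madsen and Milgram \cite{BMM}. Its vanishing on $\GO$ is the reason for our assumption on $r+3$.

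\begin{Lemma}\label{Key}
There are a prime $p$, depending only on $r$, and for every finite complex $Y$ a $\Z_{(p)}$-module $Z(Y)$ with homomorphisms
\[
\partial\colon Z(Y)\to\cS(Y),\qquad \rho\colon Z(Y)\to H^r(Y;\Q),
\]
all natural in $Y$, such that $A(Y)=\rho(Z(Y))$ has the following properties.
\begin{enumerate}
\item $A(Y)$ spans $H^r(Y;\Q)$, and its elements take values in $\Z_{(p)}$ on $H_r(Y;\Z)$.
\item $\rho(\ker\partial)\subset pA(Y)$.
\end{enumerate}
If $r=3$, then \textup{(2)} also holds for the composite of $\partial$ with $\cS(Y)\to[Y,\TopPL]$.
\end{Lemma}

\begin{proof}
Suppose first that $r=3$ or $r\equiv1\pmod4$. Take $p=2$ and localize at $2$. By Theorem~\ref{Surgery}(a) there is a map $\psi\colon K(\Z_{(2)},r+1)\to\GTop$ which is onto on $\pi_{r+1}$. Then $\psi^*\kappa$ is nonzero, so it is the mod $2$ reduction of the fundamental class. Put
\[
Z(Y)=H^r(Y;\Z_{(2)})=[\Sigma Y,K(\Z_{(2)},r+1)],\qquad \partial z=\delta(\psi\circ z),
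\]
and let $\rho$ be the change of coefficients. Property (1) is clear. If $\partial z=0$, then $\psi\circ z$ lifts to $\GO$ by \eqref{seq}, so it pulls $\kappa$ back to zero. Thus $z$ vanishes mod $2$, and so $z\in2Z(Y)$. For $r=3$ the same argument works with $\GPL$ in place of $\GO$.

Now let $r=4t-1$ with $t\ge2$. Choose a prime $p$ dividing $2^{2t-1}-1$, and localize at $p$. Note that $p-1$ does not divide $2t$, since otherwise $2^{2t}\equiv1\equiv2^{2t-1}\pmod p$. Besides the natural map $j\colon\GO\to\GTop$, Theorem~\ref{Surgery}(a) provides a second map
\[
s\colon\GO\longrightarrow\BSO\simeq\GTop .
\]
By Theorem~\ref{Surgery}(b), on $\pi_{4t}\otimes\Q$ we have $j_*=c\,s_*$ for some $c\in p\Z_{(p)}$.

Rationally, $\GO$ and $\GTop$ are products of Eilenberg--MacLane spaces. Choose $\lambda\in H^{4t}(\GTop;\Z_{(p)})$ which is nonzero on $\pi_{4t}$, and put
\[
Z(Y)=[\Sigma Y,\GTop],\qquad\partial=\delta,\qquad\rho(z)=z^*\lambda .
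\]
The map $\rho$ is additive because $\Sigma Y$ is a suspension, and (1) follows from the rational splitting. The rational class $j^*\lambda-c\,s^*\lambda$ vanishes on $\pi_{4t}(\GO)$, so it is decomposable, and hence it pulls back to zero on every suspension. If $\partial z=0$, then $z=j\circ w$ for some $w\colon\Sigma Y\to\GO$. Therefore $\rho(z)=c\,\rho(s\circ w)\in pA(Y)$.
\end{proof}

From now on $p$, $Z$, $A$, $\partial$ and $\rho$ are as in Lemma~\ref{Key}. All manifolds and covers are connected.

\begin{Definition}
A class $a\in H_r(M;\Z)$ is \emph{liftable} if it lies in the image of $H_r(M';\Z)$ for every finite cover $M'\to M$.
\end{Definition}

\begin{Lemma}\label{Div}
Let $a\in H_r(M;\Z)$ be liftable and let $u\in H^r(M;\Q)$. Suppose that for every $b\ge1$ there is a finite cover $M_b\to M$ on which the pullback of $u$ lies in $p^bA(M_b)$. Then $\langle u,a\rangle=0$.
\end{Lemma}

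\begin{proof}
Evaluating on a lift of $a$ to $M_b$ gives $\langle u,a\rangle\in p^b\Z_{(p)}$ for every $b$.
\end{proof}

The two lemmas already give a criterion for the existence of a smoothing that never becomes standard.

\begin{Corollary}\label{Crit}
Let $M$ be a closed smooth manifold of dimension at least $5$, and suppose that $H_r(M;\Z)$ contains a liftable class of infinite order. Then some finite cover of $M$ has a smoothing whose lift to no further finite cover is concordant to the standard one.
\end{Corollary}

\begin{proof}
Let $a$ be the class, and choose $u\in A(M)$ with $\langle u,a\rangle\neq0$. If the conclusion fails, then by Lemma~\ref{Key}(2) every element of $A(M')$, for every finite cover $M'$, pulls back into $pA(M'')$ for some further finite cover $M''$. Iterating, we contradict Lemma~\ref{Div}.
\end{proof}

\begin{Remark}\label{Good}
Suppose instead that $M$ is aspherical and $\pi_1(M)$ is good in the sense of Serre. Then every cohomology class of positive degree with finite coefficients, on any finite cover of $M$, dies in a further finite cover. By induction on the Postnikov tower of $\TopO$, every element of $\cS(M)$ dies in a finite cover. This applies to tori. It also applies to closed real hyperbolic manifolds defined by quadratic forms, whose groups are virtually compact special \cite{BHW} and hence good \cite{MZ}.
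\end{Remark}

\section{\label{TORI}Flat tori in finite covers}

Let $k\neq\Q$ be a totally real number field, regarded as a subfield of $\R$. Let $\cO$ be its ring of integers and $\Af$ its ring of finite adeles. We consider two cases.
\begin{enumerate}
\item[(O)] $V$ is a vector space over $k$ with a quadratic form $f$ of signature $(n,r)$, where $n>r$, and $\bG=\Spin(V)$.
\item[(U)] $V$ is a vector space over $k(\sqrt{-1})$ with a hermitian form of signature $(n,r)$, where $n\ge r$, and $\bG=\SU(V)$.
\end{enumerate}
In both cases the form is required to be positive definite at all the other real places of $k$. The $k$-group $\bG$ is simply connected, absolutely almost simple and anisotropic, and $\bG(\R)$ is connected. Its symmetric space $X$ is the space of negative definite $r$-planes in $V\otimes_k\R$ (complex planes in case (U)). It is irreducible of rank $r$, and has dimension $nr$ or $2nr$.

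By a \emph{level} we mean a torsion-free arithmetic subgroup $\Gamma\subset\bG(k)$. The quotient $M_\Gamma=\Gamma\backslash X$ is a closed manifold. A closed locally symmetric manifold is \emph{of type} (O) or (U) if it has a finite cover isometric to some $M_\Gamma$. When $n$ is even, $\SO(n,r)$ has Dynkin type $B$. In that case every closed manifold modelled on $X$ is of type (O), by Margulis' arithmeticity theorem \cite{Ma} and the classification of forms of type $B$. Here $k\ne\Q$ because an indefinite rational form in five or more variables is isotropic.

We use strong approximation \cite[Theorem 7.12]{PR}: if a simply connected, absolutely almost simple $k$-group is noncompact at a place $v$, then its $k$-points are dense in its adelic points away from $v$. We also use the congruence subgroup property.

\begin{Theorem}\label{CSP}
Every arithmetic subgroup of $\bG(k)$ is open in the topology induced from $\bG(\Af)$.
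\end{Theorem}

Centrality of the congruence kernel for these groups is due to Kneser \cite{Kn}, Rapinchuk and Tomanov. For them the central congruence kernel is dual to the metaplectic kernel, and this is trivial by \cite{PrR1}, because $\bG(\R)$ is not simply connected. See \cite[Section 9.5]{PR} and \cite{PrR2} for accounts of these results.

\begin{Definition}
Let $\bH_1,\dots,\bH_r$ be pairwise commuting $k$-subgroups of $\bG$, each a $k$-form of $\SL_2$ with $\bH_i(\R)\cong\SL_2(\R)$. For a level $\Gamma$ put $\Lambda_i=\Gamma\cap\bH_i(k)$, and let $\mu\colon\Lambda_1\times\dots\times\Lambda_r\to\Gamma$ be the multiplication homomorphism. A \emph{product class} is a class of the form
\[
\mu_*(a_1\times\dots\times a_r)\in H_r(\Gamma;\Z)=H_r(M_\Gamma;\Z),\qquad a_i\in H_1(\Lambda_i;\Z).
\]
\end{Definition}

A product class is carried by a torus. This torus usually does not lift to a given cover. However, each of its circle factors can be moved within its homology class in $\Lambda_i$, and after a fixed multiplication this gives enough freedom.

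\begin{Lemma}\label{Lift}
Let $a$ be a product class. Then some positive multiple of $a$ is liftable, and every $\bG(\R)$-invariant $r$-form on $X$ has integral zero over $a$.
\end{Lemma}

\begin{proof}
By strong approximation, the closure $K_i$ of $\Lambda_i$ in $\bH_i(\Af)$ is compact and open. So it contains a subgroup $\prod_{\q\in S}K_{i,\q}\times\prod_{\q\notin S}\SL_2(\cO_\q)$, where $S$ is a finite set of primes and $K_{i,\q}$ is open in $\bH_i(k_\q)$. The group $\SL_2(\cO_\q)$ is perfect when the residue field has more than three elements. The closed commutator subgroup of $K_{i,\q}$ is open, because the Lie algebra is perfect. Hence the closed commutator subgroup of $K_i$ has finite index $e_i$.

Let $\Gamma'$ be a normal subgroup of finite index in $\Gamma$, and put $\Lambda_i'=\Lambda_i\cap\Gamma'$. By Theorem~\ref{CSP}, the finite group $\Lambda_i/\Lambda_i'$ is a continuous quotient of $K_i$, so its abelianization is killed by $e_i$. Thus $e_ia_i$ is the image of a class $a_i'\in H_1(\Lambda_i';\Z)$. Since $\mu$ maps $\prod\Lambda_i'$ into $\Gamma'$, the class $a_1'\times\dots\times a_r'$ gives a lift of $e_1\cdots e_r\,a$ to $M_{\Gamma'}$. The factor $e_1\cdots e_r$ does not depend on $\Gamma'$, which proves the first claim.

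For the second claim, choose a maximal compact subgroup in each $\bH_i(\R)$, and a point of $X$ fixed by their product. The orbit map gives an equivariant map $(\mathbb H^2)^r\to X$, which descends to a map $\prod\Lambda_i\backslash\mathbb H^2\to M_\Gamma$ inducing $\mu$. An invariant form on $X$ pulls back to an $\SL_2(\R)^r$-invariant form on $(\mathbb H^2)^r$. This group contains the point reflections, so such a form vanishes if its degree is odd.
\end{proof}

It remains to find product classes of infinite order.

\begin{Lemma}\label{Orth}
In case \textup{(O)} there is a level with a product class of infinite order.
\end{Lemma}

\begin{proof}
We construct a flat torus, and then a cycle of codimension $r$ which meets it with constant sign.

Choose a positive element $\beta\in k$ whose other conjugates are negative, and let $W$ be the plane with the form $x^2-\beta y^2$. The orthogonal sum of $r-1$ copies of $W$ has dimension at most $\dim V-3$ and embeds in $V$ at every real place. Hence it embeds in $V$ \cite[63:21 and 66:3]{OM}. Its orthogonal complement has signature $(n-r+1,1)$. Diagonalizing the complement, we get an orthogonal decomposition
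\[
V=W_0\oplus W_1\oplus\dots\oplus W_r .
\]
Here $W_1,\dots,W_{r-1}$ are copies of $W$, the plane $W_r$ has signature $(1,1)$, and $W_0\ne0$ is totally positive definite.

For odd $i<r$, the space $W_i\oplus W_{i+1}$ has square discriminant and signature $(2,2)$. So its spin group is a product $\bH_i\times\bH_{i+1}$ of two forms of $\SL_2$, both split over $\R$. Let $\bH_r$ be the spin group of the sum of $W_r$ and a line in $W_0$. The groups $\bH_1,\dots,\bH_r$ commute pairwise. The torus $\bT=\Spin(W_1)\cdots\Spin(W_r)$ is a maximal torus of $\bH_1\cdots\bH_r$, so it is the product of one-dimensional $k$-tori $\bT_i\subset\bH_i$. Each $\bT_i$ is split over $\R$ and compact at the other real places. By Dirichlet's unit theorem, for any level $\Gamma$ the group $\Gamma\cap\bT_i(k)$ is infinite cyclic; let $\lambda_i$ be a generator. The group $\bT(\R)$ acts properly and transitively, by translations, on the flat
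\[
F=\{\ell_1\oplus\dots\oplus\ell_r:\ \ell_i\text{ a negative line in }W_i\otimes_k\R\}\subset X .
\]
So $T=\langle\lambda_1,\dots,\lambda_r\rangle\backslash F$ is an $r$-torus. Suitably oriented, it represents the product class $\mu_*([\lambda_1]\times\dots\times[\lambda_r])$.

Next we choose $\Gamma$. Take $\cO$-lattices $L_i\subset W_i$ on which the bilinear form is integral, and put $L=\bigoplus L_i$. For $i\ge1$ choose $u_i\in L_i$ with $f(u_i)>0$, and put $u_0=0$ and $u=\sum u_i$. There is a positive integer $d$ with the following two properties.
\begin{enumerate}
\item[(i)] $d$ is larger than every conjugate of $f(u)$.
\item[(ii)] If $i\ge1$, $w_i\in u_i+dL_i$ and $f(w_i)=f(u_i)$, then $w_i$ and $u_i$ lie on the same branch of the hyperbola $\{f=f(u_i)\}$ in $W_i\otimes_k\R$.
\end{enumerate}
To arrange (ii), identify $W_i$ with a quadratic extension $E_i$ of $k$, in such a way that $u_i=1$ and $f$ is $f(u_i)$ times the norm. By Chevalley's theorem \cite{Ch}, there is an integer $d_i$ such that every unit of $E_i$ congruent to $1$ modulo $d_i$ is a square. If $d$ is sufficiently divisible, then $w_i$ is such a unit. So it is positive in both factors of $E_i\otimes_k\R=\R\times\R$, which is (ii). Let $\Gamma$ be a level which preserves $L$ and acts trivially on $L/dL$. It preserves the set
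\[
\Omega=\{w\in u+dL:\ f(w)=f(u)\}.
\]

Orient the tautological $r$-plane bundle over $X$. The orientation is invariant under the connected group $\bG(\R)$. Pairing with $w\in\Omega$ defines a section of the dual bundle. It vanishes transversally along $X_w=\{P\in X:P\perp w\}$, and so co-orients this submanifold of codimension $r$. If $X_w$ meets a given compact subset of $X$, then $w$ lies in a bounded subset of $V\otimes_\Q\R$, because $f$ is positive definite on $P^\perp$ and at the other real places. Hence the family $(X_w)_{w\in\Omega}$ is locally finite. It follows that $\Gamma\backslash\bigsqcup_wX_w$ is a closed, co-oriented, immersed submanifold of $M_\Gamma$. Let $y\in H^r(M_\Gamma;\Z)$ be its dual class.

Suppose that $X_w$ meets $F$, and write $w=\sum w_i$ with $w_i\in L_i$. For $i\ge1$ the vector $w_i$ is orthogonal to a negative line in $W_i\otimes_k\R$, so $f(w_i)\ge0$. Therefore $f(w_0),\dots,f(w_r)$ are totally nonnegative, with sum $f(u)$. The same is true of the $f(u_i)$. By (i), all conjugates of $f(w_i)-f(u_i)$ have absolute value less than $d$. This difference lies in $d\cO$, so it is zero, and (ii) applies to $w_i$.

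Choose coordinates on $W_i\otimes_k\R$ in which $f=x^2-y^2$ and $u_i$ has positive first coordinate. Then $w_i=c_i(\cosh\tau_i,\sinh\tau_i)$ with $c_i>0$. Parametrize $F$ by letting $\ell_i$ be spanned by $(\sinh t_i,\cosh t_i)$. These vectors trivialize the tautological bundle over $F$, and in this trivialization the section defined by $w$ is
\[
(t_1,\dots,t_r)\longmapsto\bigl(c_1\sinh(t_1-\tau_1),\dots,c_r\sinh(t_r-\tau_r)\bigr).
\]
It has a single zero, with positive Jacobian. So all intersections of $F$ with the $X_w$ are transverse and have the same sign. Since $X_u$ meets $F$, we conclude that $\langle y,[T]\rangle\ne0$.
\end{proof}

\begin{Lemma}\label{Unit}
In case \textup{(U)} there is a level with a product class of infinite order.
\end{Lemma}

\begin{proof}
For some level $\Gamma$, the compact K\"ahler manifold $M_\Gamma$ carries a nonzero holomorphic $r$-form $\omega$; see \cite[Chapter VIII, Section 5]{BW} and \cite{An}. We also write $\omega$ for its lift to $X$. Diagonalizing the hermitian form, we find mutually orthogonal planes $U_1,\dots,U_r\subset V$ of signature $(1,1)$. Let $D_i$ be the disk of negative lines in $U_i\otimes_k\R$. Taking direct sums embeds $D=D_1\times\dots\times D_r$ holomorphically in $X$.

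We claim that $\omega$ is nonzero on $gD$ for some $g\in\bG(k)$. If not, then it vanishes on $gD$ for all $g\in\bG(\R)$, since $\bG(k)$ is dense in $\bG(\R)$. The tangent space of $X$ at $P$ is $P^*\otimes P^\perp$. It follows that $\omega$ annihilates
\[
(\xi_1\otimes\eta_1)\wedge\dots\wedge(\xi_r\otimes\eta_r)
\]
whenever the $\xi_i\in P^*$ and the $\eta_i\in P^\perp$ are orthonormal. The complex span of these $r$-vectors is invariant under the unitary groups of $P$ and $P^\perp$, hence under $\GL(P)\times\GL(P^\perp)$. So it contains the displayed $r$-vector for all linearly independent $\xi_i$ and $\eta_i$, and by continuity for arbitrary ones. Thus it is the whole exterior power, and $\omega=0$. This contradiction proves the claim.

Replace $U_i$ by $gU_i$, and put $\bH_i=\SU(U_i)$. Then $\omega$ pulls back to a nonzero holomorphic form of top degree on the product of the closed Riemann surfaces $\Lambda_i\backslash D_i$. The class of this form is a nonzero element of $\bigotimes_iH^{1,0}(\Lambda_i\backslash D_i)$. It therefore pairs nontrivially with some $a_1\times\dots\times a_r$.
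\end{proof}

\section{\label{APP}Exotic smoothings of locally symmetric spaces}

We keep the notation of Section~\ref{TORI}. Three rigidity theorems will be needed, and we state them only for the manifolds $M_\Gamma$.

\begin{Theorem}\label{Rigidity}\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Mostow \cite{Mo})} Every homotopy equivalence $M_{\Gamma_1}\to M_{\Gamma_2}$ is homotopic to an isometry.
\item[(b)] \textup{(Eberlein--Gromov \cite{Eb,BGS})} A closed Riemannian manifold of nonpositive sectional curvature with fundamental group $\Gamma$ is isometric, after rescaling, to $M_\Gamma$.
\item[(c)] \textup{(Farrell--Jones \cite{FJ2})} A homotopy equivalence from a compact manifold to $M_\Gamma\times[0,1]$ which is a homeomorphism on the boundary is homotopic, relative to the boundary, to a homeomorphism.
\end{enumerate}
\end{Theorem}

For a contravariant functor $\mathcal F$ from finite complexes to abelian groups, put
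\[
\mathcal F_\infty=\varinjlim_\Gamma\mathcal F(M_\Gamma),
\]
where the limit is taken over all levels. Let $\cC=\Aut(\bG)(k)$ be the group of $k$-automorphisms of $\bG$. Each $\theta\in\cC$ induces isometries $M_\Gamma\to M_{\theta(\Gamma)}$, so $\cC$ acts on $\mathcal F_\infty$. In particular $\bG(k)$ acts, through inner automorphisms.

A class coming from $M_\Gamma$ is fixed by $\Gamma$, which is open in $\bG(k)$ by Theorem~\ref{CSP}. Since $\bG(k)$ is dense in $\bG(\Af)$, the action of $\bG(k)$ extends uniquely to an action of $\bG(\Af)$ with open stabilizers. We have $\theta(gx)=\theta(g)\,\theta(x)$ for $\theta\in\cC$, $g\in\bG(\Af)$ and $x\in\mathcal F_\infty$. Natural transformations induce equivariant maps.

\begin{Lemma}[cf.\ \cite{FJ1,Ok}]\label{Orbit}
If smoothings of $M_{\Gamma_1}$ and $M_{\Gamma_2}$ are commensurable smooth manifolds, then their classes in $\cS_\infty$ lie in the same $\cC$-orbit. The analogous statement holds for PL structures.
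\end{Lemma}

\begin{proof}
After passing to finite covers, we have homeomorphisms $h_i\colon N_i\to M_{\Gamma_i}$ defining the two smoothings, and a diffeomorphism $\varphi\colon N_1\to N_2$. By Theorem~\ref{Rigidity}(a), the map $h_2\varphi h_1^{-1}$ is homotopic to an isometry $g$. A lift of $g$ to $X$ is induced by an $\R$-automorphism $\theta$ of $\bG$, which carries the image of $\Gamma_1$ in the adjoint group onto the image of $\Gamma_2$. These images are Zariski dense and consist of $k$-points, so $\theta\in\cC$.

A homotopy from $gh_1$ to $h_2\varphi$ defines a homotopy equivalence $N_1\times[0,1]\to M_{\Gamma_2}\times[0,1]$. By Theorem~\ref{Rigidity}(c) there is a homeomorphism with the same boundary values. It carries the product smooth structure to a concordance between the smoothings defined by $gh_1$ and by $h_2$. Thus $\theta$ takes the first class to the second. The PL case is identical.
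\end{proof}

The next lemma says that finiteness of the number of orbits is very restrictive. The one after it shows that the restriction fails for $A/pA$.

\begin{Lemma}\label{Finite}
Suppose that $\mathcal F_\infty$ has finitely many $\cC$-orbits. Then there is a prime $\q$ of $k$ such that $\bG$ splits over $k_\q$ and $\bG(k_\q)$ acts trivially on $\mathcal F_\infty$.
\end{Lemma}

\begin{proof}
An open subgroup of $\bG(\Af)$ contains a hyperspecial maximal compact subgroup of $\bG(k_\q)$ for almost all $\q$, and $\bG$ splits at infinitely many $\q$. So we can choose a split prime $\q$ such that each of finitely many orbit representatives is fixed by a hyperspecial subgroup of $\bG(k_\q)$. Since $\cC$ permutes the hyperspecial subgroups, every element of $\mathcal F_\infty$ is fixed by one of them.

We use the Bruhat--Tits building of $\bG(k_\q)$ \cite{Ti}, and write $K_v$ for the stabilizer of a vertex $v$. Let $x\in\mathcal F_\infty$ be fixed by $K_v$, where $v$ is hyperspecial. The group $\bG$ is split of type $A$, $B$ or $D$ over $k_\q$. So a chamber containing $v$ has a second hyperspecial vertex $w$, and some element of $\bG^{\mathrm{ad}}(k_\q)$ takes $v$ to $w$. By weak approximation for adjoint groups \cite[Theorem 7.8]{PR}, we can choose this element $\theta$ in $\bG^{\mathrm{ad}}(k)\subset\cC$. Then $x'=\theta(x)$ is fixed by $K_w$.

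Since $\bG$ is simply connected, the affine Tits system shows that the only subgroups of $\bG(k_\q)$ containing $K_v\cap K_w$ are $K_v\cap K_w$, $K_v$, $K_w$ and $\bG(k_\q)$. The stabilizer of $x+x'$ contains $K_v\cap K_w$, and it also contains a maximal compact subgroup. Hence it contains $K_v$ or $K_w$. It follows that one of $x$ and $x'$ is fixed by both $K_v$ and $K_w$, and so by $\bG(k_\q)$. As $\theta$ normalizes $\bG(k_\q)$, in either case $x$ is fixed by $\bG(k_\q)$.
\end{proof}

\begin{Lemma}\label{Nontrivial}
If $\bG$ splits over $k_\q$, then $\bG(k_\q)$ acts nontrivially on $A_\infty/pA_\infty$.
\end{Lemma}

\begin{proof}
By Lemmas~\ref{Lift}, \ref{Orth} and~\ref{Unit}, there are a level $\Gamma$ and a liftable class $a\in H_r(M_\Gamma;\Z)$ of infinite order over which all invariant forms have integral zero. Put $H_\infty=\varinjlim H^r(M_{\Gamma'};\Q)$. The maps in this limit are injective, and $A_\infty$ is a $\Z_{(p)}$-submodule spanning $H_\infty$. The subgroup
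\[
D=\bigcap_{b\ge1}p^bA_\infty
\]
is a $\bG(\Af)$-invariant $\Q$-subspace. By Lemma~\ref{Div}, every element of $D\cap H^r(M_\Gamma;\Q)$ vanishes on $a$.

Suppose that $\bG(k_\q)$ acts trivially on $A_\infty/pA_\infty$. Then it acts trivially on each $p^iA_\infty/p^{i+1}A_\infty$, so it acts on $A_\infty/p^bA_\infty$ through a nilpotent group. But $\bG(k_\q)$ is perfect, so this action is trivial as well. Hence
\[
gu-u\in D\qquad\text{for all }g\in\bG(k_\q)\text{ and }u\in H_\infty .
\]
Let $K$ be the closure of $\Gamma$ in $\bG(\Af)$. Averaging over $K$ gives a projection $e$ of $H_\infty$ onto $H^r(M_\Gamma;\Q)$, and $e$ preserves $D$. Therefore
\begin{equation}\label{hecke}
\langle e(gu),a\rangle=\langle u,a\rangle\qquad\text{for all }g\in\bG(k_\q)\text{ and }u\in H^r(M_\Gamma;\Q).
\end{equation}
By linearity the same holds with real coefficients.

The $L^2$ product of harmonic forms, divided by the volume, defines an inner product $(\ ,\ )$ on $H_\infty\otimes\R$. It is invariant under $\bG(k)$, hence under $\bG(\Af)$. Let $u_0\in H^r(M_\Gamma;\R)$ be the class with $(u,u_0)=\langle u,a\rangle$ for all $u\in H^r(M_\Gamma;\R)$. It is nonzero, because $a$ has infinite order. By \eqref{hecke},
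\[
(gu_0,u_0)=(e(gu_0),u_0)=(u_0,u_0)\qquad\text{for all }g\in\bG(k_\q).
\]
Since $g$ acts isometrically, $gu_0=u_0$. So the harmonic form on $X$ representing $u_0$ is invariant under $\bG(k)\cap K\bG(k_\q)$. By strong approximation away from $\q$, this group is dense in $\bG(\R)$. Thus the form is $\bG(\R)$-invariant, and $(u_0,u_0)=\langle u_0,a\rangle=0$. This is a contradiction.
\end{proof}

We can now prove the theorem announced in the introduction.

\begin{Theorem}\label{Main}
Let $r$ be an odd positive integer such that $r+3$ is not a power of $2$, and let $M$ be a closed locally symmetric manifold of rank $r$ and of type \textup{(O)} or \textup{(U)}. Then there are closed smooth manifolds $N_1,N_2,\dots$, each homeomorphic to a finite cover of $M$, such that no two of
\[
M,\ N_1,\ N_2,\ \dots
\]
have diffeomorphic finite covers. If $r=3$, no two of them have PL homeomorphic finite covers.
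\end{Theorem}

\begin{proof}
Apply Lemma~\ref{Finite} to the functor $A/pA$. Together with Lemma~\ref{Nontrivial}, it shows that $A_\infty/pA_\infty$ has infinitely many $\cC$-orbits. Choose $z_1,z_2,\ldots\in Z_\infty$ whose images under $\rho$ lie in distinct nonzero orbits.

By Lemma~\ref{Key}(2), the map $\rho$ induces a $\cC$-equivariant homomorphism from the subgroup $\partial Z_\infty\subset\cS_\infty$ onto $A_\infty/pA_\infty$. Hence $0,\partial z_1,\partial z_2,\dots$ lie in distinct $\cC$-orbits of $\cS_\infty$. Represent $\partial z_i$ by a smoothing $N_i$ of some $M_{\Gamma_i}$ which covers $M$. By Lemma~\ref{Orbit}, the manifolds $M,N_1,N_2,\dots$ are pairwise incommensurable. For $r=3$, the last sentence of Lemma~\ref{Key} and the PL case of Lemma~\ref{Orbit} give the PL statement in the same way.
\end{proof}

\begin{Corollary}\label{NPC}
No finite cover of any $N_i$ admits a Riemannian metric of nonpositive sectional curvature. In case \textup{(U)}, no finite cover of any $N_i$ admits a K\"ahler structure.
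\end{Corollary}

\begin{proof}
A finite cover $N'$ of $N_i$ is homeomorphic to some $M_\Gamma$. If $N'$ had nonpositive curvature, it would be diffeomorphic to $M_\Gamma$ by Theorem~\ref{Rigidity}(b). If it were K\"ahler in case (U), it would be biholomorphic or conjugate biholomorphic to $M_\Gamma$ by Siu's theorem \cite{Si}. Either conclusion contradicts Theorem~\ref{Main}.
\end{proof}

For a concrete example, take $k=\Q(\sqrt2)$ and
\[
f=x_1^2+x_2^2+x_3^2+x_4^2-\sqrt2\,(x_5^2+x_6^2+x_7^2).
\]
This gives the $12$-dimensional manifolds mentioned in the introduction. By Remark~\ref{Good}, the conclusion of Theorem~\ref{Main} is false for the analogous forms of signature $(n,1)$, $n\ge5$.

The argument does not cover even rank, or the ranks $5,13,29,\dots$. Nor does it cover the quotients of complex Lie groups treated in \cite{Ok}. In any of these cases, a liftable class of infinite order in a suitable odd degree would give, by Corollary~\ref{Crit}, a smoothing that stays exotic in all finite covers. We do not know whether such classes exist there.

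\end{document}
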